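# The weight part of Serre's conjecture at very ramified primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K/\mathbb Q_p$ be a finite extension with ramification index $e>p$. We show that a semisimple $\bar\rho:G_K\to \mathrm{GL}_n(\bar{\mathbb F}_p)$ lies on every non-Steinberg component of the reduced Emerton–Gee stack allowed by its determinant. For $p$ odd and any $K$, we show that the branches of a tamely potentially crystalline deformation ring which meet the ordinary locus of the stack are potentially diagonalizable.

We deduce the weight part of Serre's conjecture for definite unitary groups of any rank, when the representation is semisimple at $p$ and the ramification indices exceed $p$. We assume the Taylor–Wiles conditions and the existence of one potentially diagonalizable automorphic lift. There is no genericity hypothesis.

## 1. Introduction

Let $K/\mathbb Q_p$ be a finite extension with residue field $k$ and ramification index $e$, and let $\omega$ be the mod $p$ cyclotomic character. A *Serre weight* is an irreducible $\bar{\mathbb F}_p$-representation $V$ of $\mathrm{GL}_n(k)$. The diagonal torus acts on the highest weight line of $V^\vee$ by a character $(\chi_1,\dots,\chi_n)$. Viewing the $\chi_i$ as characters of inertia, set
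$$\theta(V)=(\chi_1,\ \chi_2\omega^{-1},\ \dots,\ \chi_n\omega^{1-n}).$$
Call $V$ *compatible* with $\bar\rho$ if the product of these characters is $\det\bar\rho|_{I_K}$. This condition involves only the central character of $V$.

Gee, Herzig and Savitt [GHS18, §5] conjecture that the weights of an automorphic $\bar r$ which is semisimple at $p$ are the weights of its local crystalline lifts. We prove this at very ramified primes.

**Theorem 1.1** (Theorem 10.4). *Let $p>2$, let $F$ be a CM field, and let $\bar r:G_F\to\mathrm{GL}_n(\bar{\mathbb F}_p)$ be as in Setup 10.1. Suppose that at each place above $p$ the ramification index exceeds $p$ and $\bar r_v$ is semisimple. The following are equivalent for a Serre weight $V=\bigotimes V_v$.*

1. *$\bar r$ is modular of weight $V$.*
2. *Each $\bar r_v$ has a crystalline lift of every Hodge type lifting $V_v$.*
3. *Each $\bar r_v$ has a crystalline lift of some Hodge type lifting $V_v$.*
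4. *Each $V_v$ is compatible with $\bar r_v$.*

The theorem also holds for the wildly ramified representations of small depth in Definition 3.2.

For a tuple $\theta$ of inertial characters, let $X(\theta)$ be the closure, in the reduced Emerton–Gee stack, of the generic successive extensions with diagonal characters of type $\theta$ (Definition 2.2). If $V$ is not Steinberg at any simple root, then $X(\theta(V))$ is the irreducible component labelled by $V$. Theorem 1.1 combines two results.

**Theorem 1.2** (Theorem 5.1). *Let $e>p$ and let $\bar\rho$ be semisimple. Then $\bar\rho\in X(\theta)$ whenever $\theta_1\cdots\theta_n=\det\bar\rho|_{I_K}$.*

**Theorem 1.3** (Theorem 10.3). *Let $\bar r$ be as in Setup 10.1, with no condition on $e$ or on semisimplicity. If $\bar r_v\in X(\theta(V_v))$ for all $v\mid p$, then $\bar r$ is modular of weight $V$.*

### 1.1. Past works

**1.1.1. Rank two.** Schein [Sch08] formulated the conjecture for ramified fields, and Gee–Savitt [GS11] proved most of it in the totally ramified case. The general case was completed in [BLGG13], [GK14] and [GLS15]. In rank two all compatible weights occur for semisimple $\bar\rho$ once $e\ge p-1$.

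**1.1.2. Higher rank.** Gee–Geraghty [GG12] treat ordinary weights. Under the same global hypotheses as ours, [BLGG18] produces a modular weight among the constituents of certain Weyl modules, but in general cannot say which constituent. For generic tame representations the conjecture is proved in [LLLM23] when $p$ is unramified. For ramified $p$, [LLLM22] proves weight elimination and the modularity of the extremal weights, again generically. Genericity forces $p$ to be large compared with $e$, so it never holds in our range.

Bartlett–Le Hung–Levin [BLL26] allow any ramification when $n=3$ and $p\geq5$. They describe the weights by Breuil–Mézard cycles, which are not made explicit for ramified $K$. Bhatt–Gee–Kisin [BGK26] prove weight elimination without genericity for unramified groups. To our knowledge, for $n\ge4$ the full set of weights was not known for any semisimple representation over a ramified field.

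**1.1.3. Techniques.** Lifting generic Borel-valued points and passing to closures is the route to crystalline lifts in [EG23] and [Lin26]. Canonical Galois actions on modules of small height come from [CL11] and [EG23, §4.3]. Kisin [Kis09] introduced the method of connecting deformations through a normal moduli space of lattices, and [BLL26] combines it with torus fixed points. Section 9 adapts Herzig's change of weight [Her11]. The relation between Hecke operators and Frobenius eigenvalues on the stack is studied by Lee [Lee24].

### 1.2. The strategy

**1.2.1. Splitting off one character.** When $e$ is large, a Frobenius matrix can be perturbed freely while keeping a canonical Galois action. We perturb $\bar\rho$ so that it acquires a subcharacter of prescribed inertial type. The quotient has a matrix of the same shape as before. Hence the induction on $n$ does not increase the required ramification.

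**1.2.2. Ordinary branches.** The ordinary locus is dense in $X(\theta)$, so it singles out branches of the deformation ring at every point of $X(\theta)$, even at irreducible points. After a base change, such a branch is detected by a family of lattices of small height. We connect this family to a sum of symmetric powers of a two-dimensional family.

**1.2.3. Slopes.** An ordinary branch contains points of arbitrarily small slope. A missing Serre weight would bound the slopes of all automorphic lifts away from zero. Patching shows that these two statements contradict each other.

### 1.3. Final remarks

A bound independent of $n$ cannot be better than $e\geq p-1$. This is seen from the trivial two-dimensional representation of a totally ramified field, using [GLS15]. We do not prove the conjecture for $e\le p$, where Theorem 1.3 gives only a lower bound for the set of weights. We also do not remove the hypothesis of a potentially diagonalizable automorphic lift.

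Part I proves Theorem 1.2, Part II studies ordinary branches, and Part III contains the global argument.

---

# Part I: Semisimple points of the reduced stack

## 2. Ordinary families

Fix a uniformizer $\pi$ of $K$, and put $f=[k:\mathbb F_p]$ and $q=p^f$. Coefficients lie in a $p$-adic integer ring $\mathcal O$ with uniformizer $\varpi$ and residue field $\mathbb F$, enlarged when necessary. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$. The Artin map sends uniformizers to geometric Frobenius elements, and $\mathrm{ur}(a)$ sends these to $a$.

Write $\mathcal X_n$ for the stack of rank $n$ étale $(\varphi,\Gamma)$-modules. We use the following facts from [EG23].

* **(E1)** $\mathcal X_n$ is limit preserving and has affine diagonal (§3). For $A$ of finite type over $\mathbb F$, its $A$-points are the étale $(\varphi,G_K)$-modules over $\mathbb C^\flat_A$. With $u=\pi^\flat$ and $K_\infty=K(\pi^{1/p^\infty})$, each of these descends functorially to an étale $\varphi$-module over $(k\otimes A)((u))$ fixed by $G_{K_\infty}$ (Proposition 2.7.8).
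* **(E2)** The Herr complex is perfect in degrees $[0,2]$ and commutes with base change (Theorem 5.1.22).
* **(E3)** Each Hodge type and inertial type defines a closed substack $\mathcal X\subset\mathcal X_n$, which is a flat $p$-adic formal algebraic stack of finite type. Its finite flat points are the potentially crystalline representations of that type. Kisin's lifting ring $R$ is versal to $\mathcal X$, and the versal map comes from compatible maps $\operatorname{Spec}R/\varpi^a\to\mathcal X$ (§4.8).

The ring $R[1/p]$ is regular [Kis08, Theorem 3.3.8]. Since the diagonal is affine, a formal isomorphism between two objects of $\mathcal X_n$ over a complete local Noetherian $\mathcal O/\varpi^a$-algebra is algebraic. We use this without further comment.

Let $\psi_1,\dots,\psi_n:G_K\to\mathcal O^\times$ be potentially crystalline characters whose Hodge–Tate weights increase strictly at every embedding. Let $\mathcal U_\psi$ classify $(\varphi,\Gamma)$-modules with a full increasing flag and units $a_1,\dots,a_n$ such that

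* $\mathrm{gr}_i$ is locally isomorphic to $\psi_i\,\mathrm{ur}(a_i)$, and
* at every geometric point, no ratio $\mathrm{gr}_i/\mathrm{gr}_j$ with $i\ne j$ equals $1$ or $\omega$.

We call the $a_i$ the *parameters*. As the graded pieces are distinct, the flag is determined by the module and the parameters.

**Lemma 2.1.** *$\mathcal U_\psi$ is a tower of vector bundles over a dense open substack of $[\mathbb G_m^n/\mathbb G_m^n]$, where the action is trivial. It maps to the potentially crystalline stack $\mathcal X$ with the types of $\bigoplus\psi_i$.*

*Proof.* The module $W=\operatorname{Hom}(\mathrm{gr}_i,\mathrm{Fil}_{i-1})$ has $H^0=H^2=0$ at every point. So $H^1(W)$ is a vector bundle by (E2).

At a $\bar{\mathbb Z}_p$-point, $W$ has negative Hodge–Tate weights and is potentially crystalline by induction. Both $H^1_f(W)$ and $H^1(W)$ have rank $[K:\mathbb Q_p](i-1)$, so $\mathrm{Fil}_i$ is potentially crystalline. Thus the equations of $\mathcal X$ vanish at all $\bar{\mathbb Z}_p$-points of the smooth formal stack $\mathcal U_\psi$, and hence vanish on it. ∎

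**Definition 2.2.** The special fibre of $\mathcal U_\psi$ depends only on $\theta=(\bar\psi_i|_{I_K})_i$. Let $X(\theta)\subset\mathcal X_{n,\mathrm{red}}$ be the closure of its image.

Every tuple of characters of $I_K$ that extend to $G_K$ arises in this way.

**Lemma 2.3.** *Let $D'$ be an $\bar{\mathbb F}_p$-point of $X(\theta_2,\dots,\theta_n)$, and let $L$ be a character of type $\theta_1$ with $H^2(\operatorname{Hom}(D',L))=0$. Then every extension of $D'$ by $L$ lies in $X(\theta)$.*

*Proof.* Let $S$ be an irreducible component through $D'$ of a smooth chart of $X(\theta_2,\dots,\theta_n)$. Consider $\operatorname{Hom}(D'_S,L\,\mathrm{ur}(a))$ on $S\times\mathbb G_m$. Its $H^2$ vanishes on an affine neighbourhood of the given point. There $H^1$ commutes with base change, so the extension spreads out. A dense set of members of this irreducible family comes from $\mathcal U_\psi$. ∎

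## 3. Canonical Galois actions

Put $e_0=pe/(p-1)$. Let $u\in\mathcal O_{\mathbb C}^\flat$ be a nonzero nonunit such that
$$g(u)/u\equiv1 \pmod{u^{e_0}}\qquad\text{for all } g\in G_K.\tag{3.1}$$
The element $u=\pi^\flat$ has this property.

Let $A$ be of finite type over $\mathbb F$. A free étale $\varphi$-module over $(k\otimes A)((u))$ decomposes as $\bigoplus_{j\in\mathbb Z/f}M_j$, and $\varphi:M_{j-1}\to M_j$ has a matrix $P_j\in\mathrm{GL}_n(A((u)))$. A change of basis replaces $P_j$ by $B_j^{-1}P_j\varphi(B_{j-1})$.

Say that a matrix $Q$ has *spread* $\le h$ if $u^aQ$ and $u^{h-a}Q^{-1}$ are integral for some $a\in\mathbb Z$. The spread of $\lambda\in\mathbb Z^n$ is $\max\lambda_i-\min\lambda_i$. Say that $P$ has *size* $(h,l)$ if $P_j=Q_ju^{\lambda_j}$ with $Q_j$ of spread $\le h$ and $\lambda_j$ of spread $\le l$.

**Lemma 3.1.** *Suppose $P$ has size $(h,l)$ with $ph+l<pe$. Then $M\otimes\mathbb C^\flat_A$ has a continuous semilinear $G_K$-action commuting with $\varphi$, whose matrices satisfy $C_g\equiv1\pmod{u^{e_0-h}}$. It is the only such action with $C_g\equiv1\pmod {u^c}$ for some $c>(h+l)/(p-1)$.*

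*Proof.* Commutation with $\varphi$ means $P\varphi(C_g)=C_g\,g(P)$. For $C_g=1+Y$ this reads
$$Y=\big(Pg(P)^{-1}-1\big)+P\varphi(Y)g(P)^{-1}.$$
By (3.1), $Pg(P)^{-1}=Q\,(u/g(u))^{\lambda}g(Q)^{-1}$ is congruent to $1$ modulo $u^{e_0-h}$. The operator $Y\mapsto P\varphi(Y)g(P)^{-1}$ takes valuation $c$ to valuation at least $pc-h-l$. It is therefore contracting for $c>(h+l)/(p-1)$.

The hypothesis says exactly that $e_0-h$ lies in this range. So there is a unique solution, given by a series converging uniformly in $g$. Uniqueness gives the cocycle relation. ∎

We call this action *canonical*. By (E1) it defines an $A$-point of $\mathcal X_n$. It is compatible with base change in $A$, and with integral changes of basis preserving the size. The stabilizer of $u$ fixes the basis. If $P$ is block triangular, then so is $C_g$. If the diagonal blocks also have size $(h,l)$, they carry their canonical actions.

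In the rest of Part I we take $u=\pi^\flat$. In rank one, the matrices $P_j=a_ju^{r_j}$ give a character whose inertial type depends only on $(r_j)$. Every inertial type occurs as $(r_j)$ runs through any translate of $[0,p-1]^f$.

**Definition 3.2.** Let $0\le h<e$. A representation over $\mathbb F$ has *depth* $\le h$ if it is given by the canonical action for some $P$ of size $(h,p-1)$.

**Lemma 3.3.** *A semisimple $\bar\rho$ has depth $0$.*

*Proof.* Each irreducible summand is induced from a character of an unramified extension. So the $\varphi$-module of $\bar\rho|_{G_{K_\infty}}$ has monomial matrices with exponents in $[0,p-1]$, which have size $(0,p-1)$. The canonical action gives a representation $\bar\rho'$ that agrees with $\bar\rho$ on $G_{K_\infty}$.

The matrices $C_g$ are diagonal, so $\bar\rho'$ becomes a sum of characters over an unramified extension. Thus both representations kill wild inertia, which generates $G_K$ together with $G_{K_\infty}$. ∎

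## 4. Example: $\mathrm{GL}_2$

Let $H\ge1$ with $2H<e$. Over $\mathbb F[z]$, take for every $j$
$$P_j=\begin{pmatrix}1&z\\0&1\end{pmatrix}\begin{pmatrix}1&0\\zu^{-H}&1\end{pmatrix}=\begin{pmatrix}1+z^2u^{-H}&z\\zu^{-H}&1\end{pmatrix}.\tag{4.1}$$
This has size $(2H,0)$, and its fibre at $z=0$ is the trivial representation.

For $z\neq0$, the matrix $u^HP_j$ has the nonzero eigenvalue $z^2$ modulo $u$. Since $\varphi$ increases positive $u$-adic valuations, the eigenvector lifts to a $\varphi$-stable line. The fibre is therefore an extension of a character of exponent $H$ by a character of exponent $-H$.

So the trivial representation is a limit of reducible representations with other inertial characters. Their Frobenius eigenvalues $z^{\pm2f}$ tend to $0$ and $\infty$.

## 5. Splitting off a character

**Theorem 5.1.** *Suppose $\bar\rho$ has depth $\le h$ and $e>p+h$. Then $\bar\rho\in X(\theta)$ whenever $\theta_1\cdots\theta_n=\det\bar\rho|_{I_K}$.*

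*Proof.* We use induction on $n$, the case $n=1$ being clear. Write $P_j=Q_ju^{\lambda_j}$. After moving a scalar between the two factors, we may assume that $Q_j$ and $u^hQ_j^{-1}$ are integral and that $Q_j(0)\ne0$. After permuting the bases, $\lambda_{j,1}$ is a smallest entry of $\lambda_j$.

*Step 1: the family.* Choose $m_j\in[0,p-1]$ so that the exponents $r_j=\lambda_{j,1}-m_j$ give the type $\theta_1$. Obtain $\mu_j$ from $\lambda_j$ by adding $1$ to a smallest one of the last $n-1$ entries, $m_j$ times in succession. Then $\mu_{j,1}=\lambda_{j,1}$ is a smallest entry of $\mu_j$. The tuple $\mu_j'$ of the last $n-1$ entries has spread $\le p-1$, and $\mu_j$ has spread $\le2p-2$.

Let $d=\mathrm{diag}(u,1,\dots,1)$. For constant matrices $g_{j,i}\in\mathrm{GL}_n$, put
$$\tilde Q_j=g_{j,0}\,Q_j\,g_{j,1}\,d^{-1}g_{j,2}\,d^{-1}\cdots d^{-1}g_{j,m_j+1},\qquad \tilde P_j=\tilde Q_ju^{\mu_j}.$$
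This family has size $(h+p-1,2p-2)$, and
$$p(h+p-1)+2p-2=p(h+p+1)-2<pe.$$
Lemma 3.1 gives a map from a product of copies of $\mathrm{GL}_n$ to $\mathcal X_n$. Suitable permutation matrices give $\tilde P=P$, and the inertial type of the determinant is constant. It suffices to show that a general closed point maps into $X(\theta)$.

*Step 2: a stable line.* The matrices $N_j=u^{-r_j}\tilde P_j$ are integral. The product $N_f(0)\cdots N_1(0)$ consists of fixed nonzero matrices separated by the independent variables $g_{j,i}$, so its trace is not identically zero. At a general point it therefore has a nonzero eigenvalue. Lifting an eigenvector by successive approximation gives primitive vectors $x_j\in\Lambda:=\mathbb F[[u]]^n$ with
$$N_j\varphi(x_{j-1})=a_jx_j,\qquad a_j\in\mathbb F^\times.$$

Since $N_j(0)x_{j-1}(0)\ne0$, the vector $x_{j-1}$ has a unit coordinate at some index $i$ with $\mu_{j,i}=\mu_{j,1}$. After a permutation we may take $i=1$. Let $B_j$ be the identity matrix with its first column replaced by $x_j$. Then
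$$B_j^{-1}\tilde P_j\varphi(B_{j-1})=\begin{pmatrix}a_ju^{r_j}&*\\0&Q'_ju^{\mu'_j}\end{pmatrix},\tag{5.1}$$
where $Q_j'$ is the lower right block of $B_j^{-1}\tilde Q_j$. The size is unchanged, because $u^{\mu_j}\varphi(B_{j-1})u^{-\mu_j}\in\mathrm{GL}_n(\mathbb F[[u]])$.

*Step 3: the quotient has depth $\le h$.* Put $\Lambda_0=g_{j,0}Q_j\Lambda$ and $\Lambda_1=\tilde Q_j\Lambda$. Then $u^h\Lambda\subset\Lambda_0\subset\Lambda$, and $\Lambda_0\subset\Lambda_1$ has colength $m_j$. Consider
$$y=a_ju^{-m_j}x_j=\tilde Q_j\cdot u^{\mu_j-\mu_{j,1}}\varphi(x_{j-1}).$$
The vector following $\tilde Q_j$ is integral, and its first coordinate is a unit. So $y$ and the last $n-1$ columns of $\tilde Q_j$ form a basis of $\Lambda_1$.

As $x_j$ is primitive, $y$ generates a submodule of length at least $m_j$ in $\Lambda_1/\Lambda_0$. Hence $\Lambda_1=\Lambda_0+\mathbb F[[u]]y$. The columns of $Q'_j$ thus form a basis of the image of $\Lambda_0$ modulo the line through $x_j$. It follows that $Q'_j$ and $u^hQ_j'^{-1}$ are integral.

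*Step 4: conclusion.* By induction, the quotient $D'$ in (5.1) lies in $X(\theta_2,\dots,\theta_n)$. The sub $L$ has type $\theta_1$. Rescaling $a_1$ in (5.1) gives a family of the same size over $\mathbb G_m$, in which $L$ varies through its unramified twists. By Tate duality, $H^2(\operatorname{Hom}(D',L))=0$ for all but finitely many members. These members lie in $X(\theta)$ by Lemma 2.3, and so the whole family does. ∎

---

# Part II: Ordinary branches

From now on $p>2$ and $n\geq2$, and $K$ is arbitrary.

## 6. The branch through an ordinary point

Fix $\bar\rho$ and characters $\chi_1,\dots,\chi_n$ of $k^\times$. Regard their Teichmüller lifts $\tilde\chi_i$ as characters of $G_K$ that are trivial on $\pi$. Put $\psi_i=\tilde\chi_i\varepsilon^{1-i}$ and $\mathcal U=\mathcal U_\psi$. Let $\mathcal X$ and $R$ be the potentially crystalline stack and the lifting ring of $\bar\rho$ of type $\bigoplus\tilde\chi_i$ and weights $0,\dots,n-1$.

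Up to formal variables, a versal ring is the completed local ring of a smooth chart, and charts are excellent. Hence the maps $\operatorname{Spec}R/\varpi^a\to\mathcal X\otimes\mathcal O/\varpi^a$ are flat with geometrically regular fibres. Give $R$ the $p$-adic topology and set
$$\mathcal U_R=\mathcal U\times_{\mathcal X}\operatorname{Spf}R.$$
By Lemma 2.1, $\mathcal U_R$ is $\mathcal O$-flat. Its special fibre $\bar{\mathcal U}_R$ is regular, of finite type over $R/\varpi$, and flat over the torus of parameters.

A *lift* of a point $x$ of $\bar{\mathcal U}_R$ is a map $\operatorname{Spf}\Lambda\to\mathcal U_R$ sending the closed point to $x$, where $\Lambda$ is a complete discrete valuation ring with uniformizer $\varpi$. The kernel of $R\to\Lambda$ lies on exactly one irreducible component of $\operatorname{Spec}R$, because $R[1/p]$ is regular.

**Lemma 6.1.** *Every $x$ has a lift. The resulting component $C(x)$ depends only on the connected component of $\bar{\mathcal U}_R$ containing $x$.*

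*Proof.* Take a smooth chart $\operatorname{Spf}B\to\mathcal U_R$ through $x$ with $B/\varpi$ a regular domain. The local rings of $B$ at primes containing $\varpi$ are formally smooth over $\mathcal O$, so lifts exist.

The ring $B$ is an $\mathcal O$-flat domain, so $\ker(R\to B)$ lies on a unique component. Any lift of any point in the open image of the chart factors through $B$ after an unramified extension of $\Lambda$. It therefore gives that component. ∎

Suppose the graded pieces at $x$ remain generic over a finite extension $K'/K$. Then lifts restrict to lifts, so restriction to $G_{K'}$ maps $C(x)$ into $C(x|_{K'})$.

## 7. Lattices

Put $\delta=(1-n,3-n,\dots,n-1)$ and $\nu=(p-1)b\delta$ for an integer $b\ge1$. Let $\mathcal Y_\nu$ be the reduced stack of lattices in étale $\varphi$-modules whose matrices $P_j$ lie in the closure of $\mathrm{GL}_n[[u]]\,u^\nu\,\mathrm{GL}_n[[u]]$.

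This stack is of finite type and irreducible, and it is smoothly equivalent to a product of affine Schubert varieties [PR09, §2]. These are normal [Fal03], so $\mathcal Y_\nu$ is normal.

### 7.1. The ordinary locus

The matrices $N_j^{(i)}=u^{-(\nu_1+\dots+\nu_i)}\wedge^iP_j$ are integral. Define $T_0=1$ and
$$T_i=\operatorname{tr}\big(N^{(i)}_f(0)\cdots N^{(i)}_1(0)\big).$$
Let $\mathcal Y^\circ_\nu$ be the nonempty open substack where the $T_i$ are nonzero and the ratios $a_i=T_i/T_{i-1}$ are distinct.

**Lemma 7.1.** *Suppose $\omega$ and the $\chi_i$ are trivial, $u$ satisfies (3.1), and $\nu$ has spread less than $e$. The canonical action defines a map $\mathcal Y_\nu\to\mathcal X$. On $\mathcal Y^\circ_\nu$ this map lifts to $\mathcal U$, with parameters $a_i$.*

*Proof.* Since $\nu_1<\nu_2$, the product of the $N_j^{(1)}(0)$ has rank at most one. When $T_1$ is a unit, its image is a direct summand of rank one. This lifts uniquely to a $\varphi$-stable line of exponent $\nu_1$.

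In an adapted basis, the first column of $P_j$ is a unit times $u^{\nu_1}(1,0,\dots,0)^t$, and all entries are divisible by $u^{\nu_1}$. So the quotient is bounded by $(\nu_2,\dots,\nu_n)$ and has invariants $T_{i+1}/T_1$. Induction gives a full flag, which is stable under the canonical action.

Each $\nu_i$ is divisible by $p-1$. Rescaling the $i$-th graded piece by $u^{-\nu_i/(p-1)}$ makes its matrices constant, and then $G_K$ fixes the basis by uniqueness. This piece is therefore $\mathrm{ur}(a_i)$.

We obtain $\mathcal Y_\nu^\circ\to\mathcal U\to\mathcal X$. As $\mathcal Y_\nu$ is integral and $\mathcal X$ is closed in $\mathcal X_n$, all of $\mathcal Y_\nu$ maps to $\mathcal X$. ∎

### 7.2. Lattices in the trivial module

Let $\mathcal K_\nu\subset\mathrm{Gr}^f$ be the closed locus of lattices in the trivial $\varphi$-module that belong to $\mathcal Y_\nu$.

Given $n=n_1+\dots+n_r$, cut $b\delta$ into consecutive blocks of these lengths. Replace the entries of the $t$-th block by their mean $c_t$, which is an integer, and call the result $\xi^\flat$. A lattice is *standard* if, up to one permutation of the coordinates, it equals $u^{\xi^\flat}$ at every $j$.

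**Proposition 7.2.** *Suppose $f\ge2$, and let $L\in\mathcal K_\nu(\mathbb F)$. There is an $m$ prime to $p$ such that, after the substitution $u\mapsto u^m$, a connected projective subvariety of $\mathcal K_{m\nu}$ joins $L$ to a standard lattice.*

*Proof.* The constant diagonal torus acts on $\mathcal K_\nu$. The orbit closure of $L$ contains a fixed point $(u^{\xi_j})_j$, whose matrices are $u^{p\xi_{j-1}-\xi_j}$. Such a point lies in $\mathcal K_\nu$ exactly when $\xi$ lies in the polytope $\Omega\subset(\mathbb R^n)^f$ defined by
$$\ell_{j,S}(\xi):=\sum_{i\in S}(p\xi_{j-1,i}-\xi_{j,i})-(\nu_1+\dots+\nu_{|S|})\ge0$$
for $S\subset\{1,\dots,n\}$, with equality when $S$ is the whole set. Since $\nu$ is strictly increasing, the sets $S$ with $\ell_{j,S}(\xi)=0$ form a chain $\mathcal A_j$.

Call a *move* a segment in $\Omega$ that changes a single $\xi_j$ by a $\mathbb Z_{(p)}$-multiple of a root. We first reach a standard point by moves.

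Suppose $\mathcal A_j\ne\mathcal A_{j+1}$. Let $s_j(i)$ be the number of members of $\mathcal A_j$ containing $i$. The functions $s_j$ and $s_{j+1}$ define different preorders. So there are $i,i'$ with
$$s_j(i)\le s_j(i'),\qquad s_{j+1}(i)\ge s_{j+1}(i'),$$
and at least one inequality strict. Increase $\xi_{j,i}$ and decrease $\xi_{j,i'}$ by the same small amount. None of the vanishing functions $\ell_{j,S}$ or $\ell_{j+1,S}$ decreases, and at least one increases. This move lowers $\sum_j|\mathcal A_j|$. After finitely many moves, all the $\mathcal A_j$ equal one chain $\mathcal A$.

For $S\in\mathcal A$, the equations $\ell_{j,S}=0$ for all $j$ force
$$\sum_{i\in S}\xi_{j,i}=b(\delta_1+\dots+\delta_{|S|}).$$
So the face of $\Omega$ containing $\xi$ in its relative interior is parallel to the span of the roots inside the blocks of $\mathcal A$, taken independently for each $j$. The standard point attached to $\mathcal A$ lies in the same relative interior. A fine staircase along the segment between the two points is a sequence of moves.

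Choose $m$ prime to $p$ clearing all denominators. The path becomes a sequence of integral points of $m\Omega$, in which consecutive points differ by one root in one $\xi_j$. It remains to join two such lattices inside $\mathcal K_{m\nu}$.

They are the fixed points of a line $\mathbb P^1\subset\mathrm{Gr}$, which is an orbit of the $\mathrm{SL}_2$ attached to an affine root. Any torus-fixed lattice is stabilized by one of the two opposite root groups. So the position of a general point of the line relative to that lattice equals the position of one endpoint. The same holds for the Frobenius pullback of the line. Since $f\ge2$, the lattices at $j\pm1$ stay fixed while the lattice at $j$ moves. Hence the line lies in $\mathcal K_{m\nu}$. ∎

## 8. Potential diagonalizability and slopes

Potential diagonalizability is constant on the components of $\operatorname{Spec}R[1/p]$ and can be checked after a finite extension [BLGGT14, §1.4]. It is preserved by sums, symmetric powers and crystalline twists, since these operations map components into components. Every two-dimensional crystalline representation with weights $\{0,1\}$ is potentially diagonalizable [GK14, Lemma 4.4.1].

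**Theorem 8.1.** *Every component $C(x)$ is potentially diagonalizable.*

*Proof.* *Step 1: reduction to a curve.* Choose a finite extension of residue degree at least two that kills $\bar\rho$, $\omega$ and the $\tilde\chi_i$. By flatness over the torus of parameters, we can move $x$ in its connected component so that its graded pieces remain distinct over this extension. Replace $K$ by this extension.

We may further take $x$ to be a closed point of an affine chart of $\bar{\mathcal U}_R$. Its image in $\operatorname{Spec}R/\varpi$ has closure of dimension at most one. So $x$ is given by a local map $R\to\mathbb F[[z]]$, together with a flag on the resulting module $D$ over $\kappa=\mathbb F((z))$.

*Step 2: a lattice.* Let $M$ be the $\varphi$-module of $D$, with $u=\pi^\flat$. Its components are free, since $\mathbb F[[z]]((u))$ is a principal ideal domain.

Over $\kappa((u))$, the flag gives upper triangular matrices with constant diagonal. Change the basis by $u^{b\delta}$. The $(i,i')$ entry is multiplied by $u^{b(\delta_{i'}-\delta_i)}u^{\nu_{i'}}$. For large $b$, the new basis therefore spans a lattice in $\mathcal Y_\nu^\circ(\kappa)$ with the parameters of $x$.

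By ind-properness of the affine Grassmannian, this lattice extends over $\mathbb F[[z]]$. Its special fibre is a point $L\in\mathcal K_\nu$. Proposition 7.2 gives an integer $m$ and a connected variety $Z\subset\mathcal K_{m\nu}$ joining $L$ to a standard lattice.

*Step 3: a ramified base change.* Put $u'=u^{1/m}$ and $K_s=K(\pi^{1/mp^s})$, using compatible roots. Then $u'$ satisfies (3.1) for $K_s$.

We have two families of Galois modules with lattices: the family $D$, and the trivial family on $Z$. Both are defined over bases of finite type, by (E1). In local bases of the lattices, the matrices $C_g$ equal $1$ for $g\in\bigcap_sG_{K_s}$. By continuity and compactness, they are as close to $1$ as we like on $G_{K_s}$ for large $s$.

Take $s$ also so large that $m\nu$ has spread less than $e(K_s)$. By Lemma 3.1, both actions of $G_{K_s}$ are canonical. Replace $K,u,b$ by $K_s,u',mb$.

*Step 4: changing the point.* The stack
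$$\mathcal Y_R=\mathcal Y_\nu\times_{\mathcal X}\operatorname{Spec}R/\varpi$$
is Noetherian and normal, because it maps to $\mathcal Y_\nu$ by a regular morphism. The curve $\operatorname{Spec}\mathbb F[[z]]$ and the variety $Z$ map to it and meet at $L$. So they lie in one connected component $W$, which is irreducible.

The open substack $W^\circ\subset W$ above $\mathcal Y_\nu^\circ$ is connected. By Lemma 7.1 it maps to $\bar{\mathcal U}_R$, and its image contains $x$. By Lemma 6.1, we may replace $x$ by the generic point of any curve through the standard lattice whose generic point lies above $\mathcal Y^\circ_\nu$.

*Step 5: symmetric powers.* Let the standard lattice have blocks $n_t$ and means $c_t$. Let $\mathfrak N$ be the lattice (4.1) over $\mathbb F[[z]]$, with $H=(p-1)b$. Its generic point has parameters $z^{\pm2f}$.

Let $R_2$ be the crystalline lifting ring of the trivial two-dimensional representation with weights $\{0,1\}$, and let $\rho_2$ be its universal lift. By Lemma 7.1, $\mathfrak N$ gives a nonconstant map $R_2\to\mathbb F[[z]]$ and a point $x_2$ of $\bar{\mathcal U}_{R_2}$. Choose $y$ in the maximal ideal of $R_2$ with nonzero image $\bar y$. The representation
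$$\bigoplus_{t=1}^r\operatorname{Sym}^{n_t-1}(\rho_2)\otimes\varepsilon^{-(n_1+\dots+n_{t-1})}\,\mathrm{ur}\big((1+y)^t\big)\tag{8.1}$$
has weights $0,\dots,n-1$. After permuting the basis to match the standard lattice, it defines a map $R\to R_2$.

Over $\mathbb F[[z]]$, the $\varphi$-module of (8.1) contains the lattice
$$\bigoplus_t u^{c_t}\operatorname{Sym}^{n_t-1}\mathfrak N\otimes\mathrm{ur}\big((1+\bar y)^t\big).$$
This lattice belongs to $\mathcal Y_\nu$ and specializes to the standard lattice. The Galois action on it is trivial modulo $u^{e_0-2H}$, so it is canonical. Generically the lattice is triangular with exponents $\nu$, and its parameters are
$$z^{2f(n_t+1-2i)}(1+\bar y)^t,\qquad 1\le t\le r,\quad 1\le i\le n_t.$$
These are distinct, so by Step 4 we may take $x$ to be this generic point.

Applying (8.1) to a lift of $x_2$ gives a lift of $x$. Thus $C(x)$ contains the image of $C(x_2)$, whose closed points in characteristic zero are potentially diagonalizable. ∎

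A *refinement* of a $\bar{\mathbb Q}_p$-point $\rho$ of $R$ is a tuple $a=(a_1,\dots,a_n)$ with
$$\mathrm{WD}(\rho)^{\mathrm{ss}}\cong\bigoplus_i\tilde\chi_i\,\mathrm{ur}(q^{i-1}a_i).$$
The other refinements arise by permuting the values $q^{i-1}a_i$ among indices with the same $\chi_i$. For a Laurent polynomial $\Theta$, let $\mathcal P_\Theta(X)=\prod(X-\Theta(a))$, the product running over these permutations.

**Lemma 8.2.** *The coefficients of $\mathcal P_\Theta$ are interpolated by elements of $R[1/p]$. For a lift $R\to\Lambda$ with parameters $a$, the element $\Theta(a)$ is a root of the image of $\mathcal P_\Theta$.*

*Proof.* By Newton's identities on each inertial isotypic part, it suffices to treat $\operatorname{tr}\mathrm{WD}(w)$ for $w\in W_K$ of positive degree. Factor $\operatorname{Spf}R\to\mathcal X$ through a smooth affine chart $\operatorname{Spf}R_0$. We construct the trace in $R_0[1/p]$.

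Let $K'/K$ be the finite extension whose Weil group is generated by $w$ and the common kernel of the $\chi_i$ on $I_K$. Our representations are crystalline over $K'$, and $w$ acts as the linearized crystalline Frobenius.

The Breuil–Kisin lattices of height $\le n-1$ over $K'$ are parametrized by a projective $R_0$-scheme $Z$; see [Kis08, §1] and [PR09]. Each lattice in such a crystalline representation has exactly one Breuil–Kisin lattice [Kis06]. So the proper map $Z[1/p]_{\mathrm{red}}\to\operatorname{Spec}R_0[1/p]$ is bijective on geometric closed points. Its target is regular, so it is an isomorphism. The trace of Frobenius on the lattice modulo $u$ is the required function.

On the smooth formal stack $\mathcal U\times_{\mathcal X}\operatorname{Spf}R_0$, this function equals $\sum_i\tilde\chi_i(w)(q^{i-1}a_i)^{\deg w}$, because it does so at all $\bar{\mathbb Z}_p$-points. Now pull back to $\Lambda$. ∎

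**Corollary 8.3.** *Suppose $\bar\rho\in X(\chi_1,\chi_2\omega^{-1},\dots,\chi_n\omega^{1-n})$. Let $\Theta\in\mathcal O[a_1^{\pm1},\dots,a_n^{\pm1}]$ be nonzero modulo $\varpi$, and let $0<\gamma<1$. Then $R$ has a potentially diagonalizable point with a refinement satisfying $|\Theta(a)|>\gamma$.*

*Proof.* By flatness, the generic point of this component lifts to $\operatorname{Spec}R/\varpi$. So $\bar{\mathcal U}_R$ has a point $x$ with algebraically independent parameters. For any lift of $x$, the element $\Theta(a)$ is a unit of $\Lambda$.

Suppose the corollary fails. By Theorem 8.1, we then have $|\Theta(a)|\le\gamma$ for all refinements of all $\bar{\mathbb Q}_p$-points of $C(x)$. Choose $N$ with $\gamma^N\le|\varpi|$. The coefficients of $\mathcal P_{\Theta^N/\varpi}$ are bounded by $1$ on $C(x)$. Hence they lie in the normalization of its coordinate ring [dJ95, Proposition 7.3.6]. By Lemma 8.2, $\Theta(a)^N/\varpi$ is integral over $\Lambda$, a contradiction. ∎

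---

# Part III: Serre weights

## 9. Hecke operators

Write $K_0=\mathrm{GL}_n(\mathcal O_K)$. Let $I$ be the upper Iwahori subgroup and $N_0$ the group of integral upper unipotent matrices. Let $T^{++}$ be the set of $t=\mathrm{diag}(\pi^{t_1},\dots,\pi^{t_n})$ with $t_1>\dots>t_n$.

For a smooth representation $\mathcal V$ of $\mathrm{GL}_n(K)$, the operators $U_t=\sum_{g\in N_0/tN_0t^{-1}}gt$ act on the eigenspace $\mathcal V^{I,\chi}$. They satisfy $U_sU_t=U_{st}$. For $\Theta=\sum c_ta^t$, put $\Theta(U)=\sum c_tU_t$.

**Lemma 9.1.** *Let $\sigma$ be a Serre weight with highest weight character $\chi$. There is a nonzero $\Theta=\sum_{t\in T^{++}}c_ta^t$ over $\mathbb F$ with the following property. If $\mathcal V$ is smooth over $\mathbb F$ and $\operatorname{Hom}_{K_0}(\sigma,\mathcal V)=0$, then $\Theta(U)$ kills $\mathcal V^{I,\chi}$.*

*Proof.* Choose a highest weight vector $v_\sigma$. Let $\ell_\sigma$ be the linear form that is invariant under the lower unipotent group and satisfies $\ell_\sigma(v_\sigma)=1$. For $t\in T^{++}$ and $w\in\mathcal V^{I,\chi}$, define a $K_0$-map $\Phi_{\sigma,t}(w):\sigma\to\mathcal V$ by
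$$x\longmapsto\sum_{g\in K_0/(K_0\cap tK_0t^{-1})}\ell_\sigma(g^{-1}x)\,gtw.$$
Each term depends only on the coset. Indeed, an element $g$ of $K_0\cap tK_0t^{-1}$ is lower triangular modulo $\pi$, and $t^{-1}gt\in I$ has the same diagonal.

Choose a weight $\sigma_0$ with character $\chi$ whose restricted highest weight is nonzero on each simple coroot at some embedding of $k$. The function $g\mapsto\ell_{\sigma_0}(gv_{\sigma_0})$ is a product of positive powers of all proper leading principal minors and a power of the determinant. So it vanishes off the big cell. The Iwahori decomposition gives
$$\Phi_{\sigma_0,t}(w)(v_{\sigma_0})=U_tw.\tag{9.1}$$

Let $\tau_r$ be the Hecke operator $\phi\mapsto\Phi_{\sigma_0,r}(\phi(v_{\sigma_0}))$ on $\operatorname{Hom}_{K_0}(\sigma_0,\mathcal V)$. For $r\in T^{++}$, it spans the operators supported on $K_0rK_0$, because the unipotent invariants and coinvariants of $\sigma_0$ are lines.

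Fix $t$ and consider the composite
$$\phi\longmapsto\Phi_{\sigma_0,s}\Big(\Phi_{\sigma,t}\big(\phi(v_{\sigma_0})\big)(v_\sigma)\Big).$$
This is a Hecke operator supported on $K_0sK_0tK_0$. For sufficiently dominant $s$, it therefore equals $\sum_{r\in T^{++}}c_r\tau_r$, with coefficients independent of $\mathcal V$. Only the pair of trivial cosets contributes to $stK_0$, so $c_{st}=1$.

The composite factors through $\operatorname{Hom}_{K_0}(\sigma,\mathcal V)=0$. Apply it to $\Phi_{\sigma_0,t}(w)$ and use (9.1). We obtain $\sum c_rU_{rt}w=0$. ∎

For a product of such groups and $\sigma=\bigotimes\sigma_v$, the same proof gives $\Theta=\prod\Theta_v$.

## 10. The weight part of Serre's conjecture

**Setup 10.1.** Let $p>2$ and let $F/F^+$ be a CM extension that is unramified at all finite places and split above $p$. If $n$ is even, assume $4\mid n[F^+:\mathbb Q]$. Let $G$ be the definite unitary group of [BLGG18, §2]. Let $\bar r:G_F\to\mathrm{GL}_n(\mathbb F)$ satisfy the following conditions.

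* It is unramified at the places not split over $F^+$.
* We have $\zeta_p\notin F$, and $\bar r(G_{F(\zeta_p)})$ is adequate.
* It has a lift that is potentially diagonalizable above $p$ and is attached to a regular algebraic conjugate self-dual cuspidal representation.

For each place $v\mid p$ of $F^+$, fix a place of $F$ above it, and let $\bar r_v$ be the restriction of $\bar r$ there.

A tame level $U^p$ is *good* if it is sufficiently small and hyperspecial at inert places. Write $S(U^p,\mathbb F)_{\bar r}$ for the $\bar r$-part of the mod $p$ automorphic forms of tame level $U^p$. As in [BLGG18, Definition 2.1.9], $\bar r$ is *modular of weight $V$* if $V^\vee$ embeds in this space for some good $U^p$.

Fix characters $\chi_v$ as in Section 6, and put $R=\widehat\bigotimes_vR_v$. Call a $\bar{\mathbb Q}_p$-point of $R$ *automorphic* if it is the restriction of a lift $r_\Pi$ of $\bar r$, where $\Pi$ is an automorphic representation of $G$ of trivial weight and good tame level. We use three known results.

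**(G1) Local–global compatibility** (see [BLGG18, §2]). With the usual normalization of Hecke operators, $\Pi_v$ is generic and corresponds to $\mathrm{WD}(r_{\Pi,v})$ after twisting by $|\det|^{(1-n)/2}$. If $\bar r$ is modular of weight $V$, then each $\bar r_v$ has crystalline lifts of all Hodge types lifting $V_v$ [BLGG18, Lemma 2.1.11].

**(G2) Prescribed lifts** [BLGG13, Theorem A.4.1]. Every product of potentially diagonalizable geometric components of the $R_v$ contains an automorphic point.

**(G3) Patching** ([Tho12, §6]; for types see [LLLM23, Appendix A]). Let $y_0$ be an automorphic point. There are a ring $S=\mathcal O[[X_1,\dots,X_g,Z_1,\dots,Z_{g'}]]$, a complete local $S$-algebra $R_\infty=R\,\widehat\otimes\,R'$, and an $R_\infty$-module $M$ that is finite free over $S$, with the following properties.

* The support of $M$ is a union of irreducible components and contains a point above $y_0$.
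* Let $\mathfrak a\subset S$ be an open ideal and $m$ an integer. A space of framed forms of Taylor–Wiles level gives an $R\otimes S$-module $M_Q$ with $M_Q/\mathfrak a\cong M/\mathfrak a$. It is finite free over $S/((1+X_i)^{p^{m_i}}-1)_i$ for some $m_i\ge m$. The eigensystems of $R$ on its $\bar{\mathbb Q}_p$-fibres are automorphic points.

**Lemma 10.2.** *Let $s\in R[1/p]$ satisfy $|s|\le1$ at all automorphic points. Then $|s(y)|\le1$ at every point $y=(y_v)$ with all $y_v$ potentially diagonalizable.*

*Proof.* By (G2), choose an automorphic $y_0$ on the component of $y$, and apply (G3). After enlarging $\mathcal O$, the components of $R_\infty$ are products of components of $R$ and $R'$. So the support of $M$ contains a point above $y$.

Write $s=\varpi^{-c}s_0$ with $s_0\in R$. Let $X^d+\sum_i A_iX^{d-i}\in S[X]$ be the characteristic polynomial of $s_0$ on $M$. It suffices to show $A_i\in\varpi^{ci}S$, since $s_0(y)$ is a root of a specialization of this polynomial.

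Let $\zeta:S\to\bar{\mathbb Z}_p$ send each variable to a $p$-power root of unity minus one. Given $N$, apply (G3) with $\mathfrak a=\zeta^{-1}(\varpi^N\bar{\mathbb Z}_p)$ and $m$ large. The specialization of our polynomial at $\zeta$ is then congruent modulo $\varpi^N$ to the characteristic polynomial on a fibre of $M_Q$. All roots of the latter are divisible by $\varpi^c$. Letting $N$ grow gives $|\zeta(A_i)|\le|\varpi|^{ci}$.

A power series that is nonzero modulo $\varpi$ takes absolute values arbitrarily close to $1$ at such points $\zeta$. To see this, let the orders of the roots of unity grow at very different rates, so that one monomial dominates. Hence $A_i\in\varpi^{ci}S$. ∎

**Theorem 10.3.** *In Setup 10.1, suppose $\bar r_v\in X(\theta(V_v))$ for all $v\mid p$. Then $\bar r$ is modular of weight $V=\bigotimes V_v$.*

*Proof.* Suppose not. Let $\chi_v$ be the highest weight character of $V_v^\vee$. Lift the polynomials of Lemma 9.1 to $\mathcal O$, and put $\Theta=\prod\Theta_v$.

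For every good $U^p$, the operator $\Theta(U)$ kills $S(U^p,\mathbb F)_{\bar r}^{I,\chi}$. It is therefore divisible by $\varpi$ on the lattice $S(U^p,\mathcal O)_{\bar r}^{I,\tilde\chi}$.

At an automorphic point, $\Pi_v$ is generic and its parameter has no monodromy, so it is a full principal series. Its Jacquet module shows that each refinement $a$ gives an eigenvector in $\Pi_v^{I,\tilde\chi_v}$ on which $U_t$ acts by $a^t$. Hence $|\Theta(a)|\le|\varpi|$ for every tuple of refinements of every automorphic point.

The coefficients of $\mathcal P_{\Theta/\varpi}$, formed over all places above $p$, lie in $R[1/p]$ by Lemma 8.2. We have just shown that they are bounded by $1$ at automorphic points. By Lemma 10.2, they are bounded by $1$ at all potentially diagonalizable points. So $|\Theta(a)|\le|\varpi|$ for all refinements of those points too.

But Corollary 8.3 provides potentially diagonalizable $y_v$ with refinements such that $\prod_v|\Theta_v(a_v)|>|\varpi|$. This is a contradiction. ∎

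**Theorem 10.4.** *In Setup 10.1, suppose that each $\bar r_v$ has depth $\le h_v$, where $e(F_v^+/\mathbb Q_p)>p+h_v$. Then conditions (1)–(4) of Theorem 1.1 are equivalent. In particular, this holds when each $\bar r_v$ is semisimple and each ramification index exceeds $p$.*

*Proof.* Condition (1) implies (2) by (G1), and (2) trivially implies (3). Taking determinants shows that (3) implies (4). Under (4), Theorem 5.1 gives $\bar r_v\in X(\theta(V_v))$ for all $v\mid p$, and Theorem 10.3 gives (1). The last assertion follows from Lemma 3.3. ∎
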